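\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\gl}{\mathrm{GL}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\kd}{\mathfrak{d}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kq}{\mathfrak{q}}
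\newcommand{\ks}{\mathfrak{s}}
\newcommand{\bn}{\mathbf{N}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\br}{\mathbf{R}}
\newcommand{\bh}{\mathbf{H}}
\newcommand{\fq}{\mathbf{F}_{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rv}{\mathrm{v}}
\newcommand{\ru}{\mathrm{u}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ec}{\mathrm{Ec}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ep}{\epsilon}
\newcommand{\gs}{\gamma_{\mathrm{ss}}}
\newcommand{\gn}{\gamma_{\mathrm{nil}}}
\newcommand{\cox}{\mathsf{h}}

\title{A path formula for Arthur's weighted orbital integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We calculate Arthur's weighted orbital integrals of a parahoric lattice, for all tamely ramified reductive groups in large residue characteristic and with no regularity assumption on the element. The answer is a sum over paths of bounded length in the Bruhat--Tits building, which branch along graded Slodowy slices and flag varieties over the residue field. It implies that the integrals are exponential polynomials in the root valuations, and that Arthur's singular and nilpotent weighted orbital integrals are the constant terms of these. As applications, we count the rational points on the fundamental domains of the affine Springer fibers in all types, and we treat the Iwahori--Hecke functions on split groups.
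\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field with ring of integers $\co$, uniformizer $\ep$ and residue field $\fq$ of characteristic $p$. We extend the valuation to $\overline{F}$, with $\val(\ep)=1$. Let $G$ be a connected reductive group over $F$ which splits over a tamely ramified extension. We assume that $p>2\cox$, where $\cox$ is the largest Coxeter number of a simple factor of $G_{\overline F}$. Let $K$ be the parahoric subgroup attached to a tame point $o$ of the building (see \S\ref{MP}), let $K_{+}$ be its pro-$p$ radical and $\kk\subset\kg(F)$ its lattice. In the basic case, $G$ is split, $K=G(\co)$ and $\kk=\kg(\co)$.

Let $\gamma=\gs+\gn\in\kg(F)$ be an element with integral semisimple part. Let $Z$ and $G_{\gamma}$ be the centralizers of $\gs$ and $\gamma$, let $A$ be the maximal split central torus of $Z$, and let $M_{0}=Z_{G}(A)$. For a Levi subgroup $M\supset M_{0}$, Arthur's weighted orbital integral is
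\begin{equation}\label{J}
J_{M}(\gamma)=\int_{G_{\gamma}(F)\backslash G(F)}\one_{\kk}\big(\Ad(g)^{-1}\gamma\big)\,\rv_{M}(go)\,dg,
\end{equation}
where $\rv_{M}$ is the weight factor, $\vol(K)=1$, and a Haar measure on $G_{\gamma}(F)$ is fixed. For regular semisimple $\gamma$, Chen \cite{C2} has reduced (\ref{J}) to counting points on the fundamental domains of the affine Springer fibers, and he has carried out the count for $\gl_{2}$ and $\gl_{3}$. We calculate (\ref{J}) in general.

The calculation involves quadruples $\sigma=(H,x,r,Y)$, which we call \emph{states}. Here $H\supset Z$ is a twisted Levi subgroup, $x$ is a point of its building, $r$ is a rational number, and $Y$ is a vector in the Moy--Prasad quotient of depth $r$ at $x$. In \S\ref{path} we define explicitly an initial state $\sigma_{0}$, finitely many weighted arrows out of each state, and a value $\mu$ on the terminal states.

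\begin{thm}\label{main}
We have
$$
J_{M_{0}}(\gamma)=\frac{1}{[K:K_{+}]}\sum_{\sigma_{0}\to\sigma_{1}\to\cdots\to\sigma_{l}}w(\sigma_{0}\to\sigma_{1})\cdots w(\sigma_{l-1}\to\sigma_{l})\,\mu(\sigma_{l}),
$$
where the sum runs over the paths from $\sigma_{0}$ to a terminal state. All these paths have length $l\leq\frac12|\Phi|+2\,\rk(G)$, $\Phi$ being the root system of $G$. For $M\supset M_{0}$, the integral $J_{M}(\gamma)$ is an explicit linear combination of such sums.
\end{thm}

When $\gamma$ is regular semisimple, $\mu$ is a constant, and each weight is a power of $q$, possibly multiplied by the signed volume of an explicit polytope. The arrows are indexed by the $\fq$-points of graded Slodowy slices, by $\fq$-points of flag varieties, and by the ways to conjugate $Y$ to the leading term of $\gamma$ up to a nilpotent part. Sums over the residue field cannot be avoided, since the ordinary orbital integrals for $\mathrm{Sp}_{6}$ already count points on elliptic curves (Bernstein and Kazhdan, appendix to \cite{KL}).

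Because the length of the paths is bounded, we can sum them in closed form as the root valuations grow. Let $r_{1}<\cdots<r_{m}$ be the finite values of $\val\,\alpha(\gs)$, $\alpha\in\Phi$. There is a canonical decomposition $\gs=z_{0}+z_{1}+\cdots+z_{m}$, with $z_{0}$ central and $z_{i}$ of depth $r_{i}$ (see \S\ref{valuations}). For $n\in\bn^{m}$, let
$$
\gamma(n)=z_{0}+\sum_{i=1}^{m}\ep^{n_{1}+\cdots+n_{i}}z_{i}+\gn .
$$
This element has centralizer $G_{\gamma}$ and root valuations $r_{i}+n_{1}+\cdots+n_{i}$. Let $\delta(\gamma)=\frac12\sum\val\,\alpha(\gs)$, the sum being over the roots which don't vanish on $\gs$.

\begin{thm}\label{exp}
\begin{enumerate}
\item For fixed $Z$ and $\gn$, the integral $J_{M}(\gamma)$ depends only on the leading terms of the $\alpha(\gs)$, $\alpha\in\Phi$.
\item There are polynomials $P_{b}$ of degree at most $\dim\ka_{M}^{G}$ such that, for all $n\in\bn^{m}$,
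$$
q^{-\delta(\gamma(2n))}J_{M}\big(\gamma(2n)\big)=\sum_{\frac12|\Phi|\geq b_{1}\geq\cdots\geq b_{m}\geq0}P_{b}(n)\,q^{-2(b_{1}n_{1}+\cdots+b_{m}n_{m})},
$$
where the $b_{i}$ are integers.
\end{enumerate}
\end{thm}

The identity is exact, starting from $n=0$, and the proof calculates the $P_{b}$. Every $\gamma$ is of the form $\gamma'(2n)$ for some $\gamma'$ whose finite root valuations are at most $2\,\rk(G)$. Hence, for given $G$ and $F$, finitely many exponential polynomials give all the integrals (\ref{J}).

If $\gamma\in\km(F)$ but $Z\not\subset M$, for instance if $\gamma$ is nilpotent and $M\neq G$, the integral (\ref{J}) is not defined. The term which then enters the trace formula is defined by Arthur \cite{A2} as a limit.

\begin{cor}\label{singular}
Suppose that $F$ has characteristic $0$. Let $M$ be any Levi subgroup, $o$ a special point in its building, and $\gamma\in\km(F)$ an element with integral semisimple part. Let $a\in\mathrm{Lie}(A_{M})$ be an integral element on which all the roots of $A_{M}$ take unit values. For $n\gg0$, we have
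$$
q^{-\delta(\gamma+\ep^{2n}a)}J_{M}(\gamma+\ep^{2n}a)=\sum_{b=0}^{|\Phi|/2}P_{b}(n)\,q^{-2bn}
$$
with polynomials $P_{b}$, and Arthur's normalized weighted orbital integral of $\one_{\kk}$ at $\gamma$ equals $P_{0}(0)$.
\end{cor}

We can now go from the integrals to the fundamental domains $F_{\gamma}$, in the direction opposite to \cite{C2}.

\begin{thm}\label{fund}
Suppose that $F=\fq(\!(\ep)\!)$, that $G$ is split with simply connected derived group, that $p>|W|$, and that $\gamma$ is regular semisimple with centralizer split by a totally ramified extension. Then $|F_{\gamma}(\fq)|$ is given in terms of the path sums by the formula $(\ref{inversion})$, and the series
$$
\sum_{n\in\bn^{m}}|F_{\gamma(n)}(\fq)|\;t_{1}^{n_{1}}\cdots t_{m}^{n_{m}}
$$
is a rational function.
\end{thm}

This is the analogue for point counts, in all types, of the rationality conjecture of \cite{C1}, \S1, which concerns the Poincar\'e polynomials for split elements of $\gl_{d}$. We prove nothing about the Betti numbers. Our last result is about the group, and it covers in particular all the spherical Hecke functions.

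\begin{thm}\label{group}
Suppose that $G$ is split. Let $\gamma\in G(F)$ be regular semisimple, and let $f$ be a compactly supported function which is bi-invariant under an Iwahori subgroup of $K$. The rules of $\S\ref{hecke}$ express, in finitely many steps, the weighted orbital integral $J_{M}(\gamma,f)$ as a linear combination of path sums.
\end{thm}

Let us describe the method. We regard the weight factor as a function on the whole building, and we attach a weighted orbital integral to each state. If $r$ is less than the depth of $\gamma$, the vector $Y$ is nilpotent. We then move $x$ in the direction of a cocharacter associated to $Y$, which increases $r$. Two things happen on the way. The test function breaks into pieces indexed by a Slodowy slice, and the new nilpotent pieces belong to larger orbits. The weight factor varies, and its variation is a sum of integrals of the same kind on proper Levi subgroups. When $r$ reaches the depth of $\gamma$, the point $x$ must lie in the building of a smaller twisted Levi subgroup, where we start again. Each of these events can happen only a bounded number of times.

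The motion along the cocharacter comes from the work of Waldspurger \cite{W1} and DeBacker \cite{D1}, \cite{D2} on homogeneity, and the passage to the twisted Levi subgroup comes from Kim and Murnaghan \cite{KM}. Tsai \cite{T} has combined the two into an algorithm for the Shalika germs, and he has proved the counterpart of theorem \ref{exp} for them. His work is the closest to ours. What we add is the control of the weight factor along the motion. The weighted integrals are not invariant distributions, so the germ expansion used in \cite{T} does not apply to them. For $\gl_{n}$, the unweighted integrals at tame elements have been evaluated by Kivinen and Tsai \cite{KT}. As for the weighted ones, Waldspurger \cite{W3} and Cluckers, Hales and Loeser \cite{CHL} have compared them over different local fields with the same residue field. The nilpotent weighted orbital integrals have recently been calculated by Chaudouard \cite{Ch} for $\gl_{n}$, with no restriction on $p$; for $\mathrm{Sp}_{4}$, see Hoffmann and Wakatsuki \cite{HW}.

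\subsection*{Notations}

Lie algebras are denoted by Gothic letters, and $\rk$ is the absolute semisimple rank. We often write $gX$ for $\Ad(g)X$. Our assumption implies that $p$ is very good and prime to the order of the Weyl group $W$. So the Jordan decomposition is defined over $F$, the adjoint orbits are separable, and all the maximal tori split over tame extensions. We fix a maximal torus $T\subset Z$, take $\Phi=\Phi(G,T)$ over $\overline F$, and write $\alpha(\gamma)$ for $\alpha(\gs)$.

An $F$-subgroup $H$ is called \emph{admissible} if it contains $Z$ and becomes a Levi subgroup over the splitting field of $T$. The group $Z$ is admissible. Let $\Phi_{H}$ be the root system of $H$, and let $\kd=\kd^{H}$ be the Lie algebra over $F$ of its derived group. The algebra $\kh(F)$ is the direct sum of its center and $\kd^{H}$, and we denote by $\gamma_{H}$ the component of $\gamma$ in $\kd^{H}$. In particular, $\gamma_{Z}=\gn$. We put
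$$
r_{H}=\min_{\alpha\in\Phi_{H}}\val\,\alpha(\gamma),\qquad
\delta_{H}=\frac12\sum_{\alpha\in\Phi_{H}\setminus\Phi_{Z}}\val\,\alpha(\gamma),\qquad
d_{H}=\dim H-\dim G_{\gamma}.
$$
Then $r_{Z}=\infty$, and $r_{H}\in\bz_{(p)}$ if $H\neq Z$.

Let $\ka=X_{*}(A)\otimes\br$. We give it the Euclidean structure induced by an inner product on $X_{*}(T)\otimes\br$ which is invariant under $W$ and the Galois group. Let $A_{H}$ be the maximal split central torus of $H$, let $\ka_{H}\subset\ka$ be the corresponding subspace, $\ka^{H}$ its orthogonal complement, and $\ka_{L}^{H}=\ka_{L}\cap\ka^{H}$. We denote by $\cf^{H}$ the set of parabolic $F$-subgroups of $H$ containing $Z_{H}(A)$, and by $\cp^{H}$ the set of those with Levi factor $Z_{H}(A)$. When we write $Q=LN\in\cf^{H}$, the Levi factor $L$ contains $Z_{H}(A)$, so it is admissible. As in Arthur's work, $\cl(M)$ is the set of Levi subgroups containing $M$, $\cp(L)$ is the set of parabolic subgroups with Levi factor $L$, and $\Delta_{Q}$ is the set of simple roots of $Q$.

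\section{Weighted orbital integrals and the building}

\subsection{The Moy--Prasad quotients}\label{MP}

We refer to \cite{KP} for the facts in this subsection. Let $\cb(H)$ be the extended building of $H$ over $F$. For $x\in\cb(H)$, we have the Moy--Prasad subgroups $H_{x,s}$, the lattices $\kd_{x,s}$ and the quotients
$$
V_{x,s}=V^{H}_{x,s}=\kd_{x,s}/\kd_{x,s+}.
$$
An element $Y\in V_{x,s}$ is also regarded as a subset of $\kd$, with characteristic function $\one_{Y}$. The buildings, the lattices and the groups of positive depth satisfy descent for tame Galois extensions. In particular, for $T\subset H'\subset H$, we have $\cb(H')\subset\cb(H)$, and at a point of $\cb(H')$ these filtrations for $H'$ are induced by those for $H$.

Let $\lambda$ be a cocharacter of a maximal split torus whose apartment contains $x$. Its weight spaces are denoted by $\kd(i)$ and $V_{x,s}(i)$, and sums of them by $\kd(\leq i)$, etc. Our convention is that
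\begin{equation}\label{shift}
\kd(i)_{x+c\lambda,\,s}=\kd(i)_{x,\,s-ci},
\end{equation}
so that $\lambda(\ep)$ translates the apartment by $-\lambda$.

A point $x$ is called \emph{tame} if it becomes hyperspecial over a finite tame Galois extension $E$ which splits $H$. A point of $\cb(H')$ which is tame for $H$ is tame for $H'$, and $x+c\lambda$ is tame if $x$ is tame and $c\in\bz_{(p)}$. For such $x$ and $E$, let $\mathsf{H}$ be the geometric special fiber of the reductive $\co_{E}$-model of $H_{\mathrm{der}}$, with Lie algebra $\bar\kd$. The inertia group $\Theta$ of $E/F$ acts on $\mathsf{H}$. The group $(\mathsf{H}^{\Theta})^{\circ}$ is the reductive quotient of $H_{\mathrm{der}}$ at $x$, and the $V_{x,s}\otimes\overline{\mathbf F}_{q}$, for $s$ modulo $\bz$, are the eigenspaces of $\Theta$ on $\bar\kd$ (see also \cite{RY}, theorem 4.1). We say that $Y\in V_{x,s}$ is \emph{nilpotent} if it is so in $\bar\kd$, and we denote by $d(Y)$ the rank of $\ad\,Y$ on $\bar\kd$. It is the dimension of the orbit of $Y$, and it is even.

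The determinants of the Cartan matrices which occur are prime to $p$. Hence
\begin{equation}\label{cartan}
\alpha(\gamma_{H})\in\sum_{\beta\in\Phi_{H}}\bz_{(p)}\,\beta(\gamma),\qquad\forall\,\alpha\in\Phi.
\end{equation}
For the same reason, the depth of an element of $\mathfrak t\cap\kd^{H}$ is the minimal valuation of the roots of $H$ on it. This gives:

\begin{lem}\label{central}
Let $H'\subsetneq H$ be admissible. The element $\gamma_{H}-\gamma_{H'}$ is centralized by $H'$, and it lies in $\kd^{H}_{y,r_{H}}$ for all $y\in\cb(H')$. Its class in $V^{H}_{y,r_{H}}$ depends only on the $\alpha(\gamma)$, $\alpha\in\Phi_{H}$, modulo elements of valuation $>r_{H}$.
\end{lem}

\subsection{The weight factor}

We fix an origin in $\cb(Z)$. Let $P=M_{H}N_{P}\in\cp^{H}$, where $M_{H}=Z_{H}(A)$. Let $\bh:M_{H}(F)\to\ka$ be given by $\chi(\bh(m))=\val\,\chi(m)$ for all rational characters $\chi$. There is a unique affine map $\bh:\cb(M_{H})\to\ka$ which vanishes at the origin and satisfies $\bh(my)=\bh(m)+\bh(y)$. Every $x\in\cb(H)$ lies in $N_{P}(F)y$ for a unique $y\in\cb(M_{H})$, and we put $\bh_{P}(x)=\bh(y)$. For $Q=LN\in\cf^{H}$, the projection of $\bh_{P}(x)$ to $\ka_{L}$ is the same for all $P\subset Q$, and we denote it by $\bh_{Q}(x)$.

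So the $\bh_{P}(x)$ form an orthogonal family in the sense of Arthur. It is positive. Indeed, this reduces to the case $\dim\ka^{H}=1$, where it says that the sum of the Busemann functions at the two ends of a line is non-negative. Let $\ec^{H}(x)$ be the convex hull of the family. It lies in a translate of $\ka^{H}$, and we denote its volume by $\rv^{H}(x)$. Let $\rv^{Q}(x)$ be the volume of the face with vertices $\bh_{P}(x)$, $P\subset Q$, measured in a translate of $\ka^{L}$. These functions are invariant under $Z(F)$, and
\begin{equation}\label{face}
\rv^{Q}(ny)=\rv^{L}(y),\qquad\forall\,n\in N(F),\ y\in\cb(L).
\end{equation}
The weight $\rv_{M}(x)$ in (\ref{J}) is the volume of the projection of $\ec^{G}(x)$ to $\ka_{M}^{G}$. If $o\in\cb(M)$ is special, $\rv_{M}(go)$ is the usual weight factor. Following \cite{C2}, we omit Arthur's factor $(\log q)^{\dim\ka_{M}^{G}}$.

For $Q=LN\in\cf^{H}$ and $X\in\ka_{L}^{H}$ in the positive chamber of $Q$, let $\ru_{Q}(X)$ be the volume of the polytope
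$$
\{a\in\ka_{L}^{H}\mid\alpha(a)\geq0,\ \varpi_{\alpha}(a-X)\leq0,\ \forall\,\alpha\in\Delta_{Q}\},
$$
where the $\varpi_{\alpha}$ are the fundamental weights. It is a homogeneous polynomial in $X$, which we extend to $\ka_{L}$ by projection. We have $\ru_{H}=1$. Arthur's formula for the product of two $(G,M)$-families (\cite{A1}, lemmas 2.2 and 6.3) states that
\begin{equation}\label{split}
\rv^{H}(x')=\sum_{Q\in\cf^{H}}\rv^{Q}(x)\,\ru_{Q}\big(\bh_{Q}(x')-\bh_{Q}(x)\big),\qquad\forall\,x,x'\in\cb(H).
\end{equation}
His descent formula (\cite{A3}, \S7) states that
\begin{equation}\label{descent}
\rv_{M}(x)=\sum_{L\in\cl(M_{0})}d^{G}_{M_{0}}(M,L)\,\rv^{Q_{L}}(x),
\end{equation}
with certain $Q_{L}\in\cp(L)$ and explicit constants $d^{G}_{M_{0}}(M,L)$ which vanish unless $\ka^{M}\oplus\ka^{L}=\ka^{G}$.

\begin{lem}\label{restrict}
Let $Z\subset H'\subset H$ be connected reductive $F$-subgroups of $G$, and let $x\in\cb(H')$. Then $\rv^{H}(x)=\rv^{H'}(x)$ if $\ka_{H'}=\ka_{H}$, and $\rv^{H}(x)=0$ otherwise.
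\end{lem}

\begin{proof}
Both $\cp^{H}$ and $\cp^{H'}$ are defined by the generic cocharacters of $A$, so $P\mapsto P'=P\cap H'$ is a surjection from the first to the second. Write $x=ny$ with $n\in N_{P'}(F)$ and $y\in\cb(M_{H'})$. Then $n\in N_{P}(F)$ and $y\in\cb(M_{H})$. By uniqueness, the map $\bh$ for $M_{H}$ restricts to the one for $M_{H'}$. So $\bh_{P}(x)=\bh_{P'}(x)$, and $\ec^{H}(x)=\ec^{H'}(x)$ lies in a translate of $\ka^{H'}$.
\end{proof}

\subsection{The states}

Consider a quadruple $\sigma=(H,x,r,Y)$ with $H$ admissible, $x\in\cb(H)$ tame, $r\in\bz_{(p)}$ and $Y\in V^{H}_{x,r}$. We put $b(\sigma)=\frac12(d_{H}-d(Y))\in\bz$ and
$$
C(\sigma)=C(\sigma;\gamma)=\frac{1}{\vol(H_{x,0+})}\int_{G_{\gamma}(F)\backslash H(F)}\one_{Y}(h^{-1}\gamma_{H})\,\rv^{H}(hx)\,dh.
$$
The integral converges. Indeed, $h^{-1}\gs$ is bounded on the support of the integrand and the orbit of $\gs$ is closed, so $h$ stays in a compact subset of $Z(F)\backslash H(F)$. What remains is a nilpotent orbital integral on $Z$, which converges by \cite{R}, \cite{M}. The number $C(\sigma)$ doesn't change if we replace $(x,Y)$ by $(gx,gY)$, $g\in H(F)$.

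\begin{defn}
We call $\sigma$ a \emph{nilpotent state} if $b(\sigma)\geq0$, $r<r_{H}$ and $Y$ is nilpotent. We call it a \emph{critical state} if $b(\sigma)\geq0$ and $r=r_{H}$. A state is \emph{terminal} if $H=Z$ and $b(\sigma)=0$.
\end{defn}

\begin{lem}\label{vanish}
We have $C(\sigma)=0$ if $\sigma$ is not a state, and also if $r=r_{H}$ and $Y$ is nilpotent.
\end{lem}

\begin{proof}
Suppose that $Y$ contains a conjugate $X$ of $\gamma_{H}$. Take $E$ as in \S\ref{MP}, containing an element $\pi$ of valuation $r$. Then $\pi^{-1}\ad\,X$ preserves the lattice of depth $0$ at $x$ in $\kd\otimes E$, and it reduces to $\ad\,Y$. Its rank is $d_{H}$, and its non-zero eigenvalues are the $\pi^{-1}\alpha(\gamma)$, $\alpha\in\Phi_{H}\setminus\Phi_{Z}$. So $d(Y)\leq d_{H}$, $r\leq r_{H}$, and $Y$ is nilpotent if and only if $r<r_{H}$.
\end{proof}

Choose $\eta\in\bz_{(p)}$, $\eta>0$, such that $\kk=\kg_{o,(-\eta)+}$. The \emph{initial state} is $\sigma_{0}=(G,o,-\eta,0)$. As the central component of $\gamma$ is integral,
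\begin{equation}\label{initial}
J_{M_{0}}(\gamma)=[K:K_{+}]^{-1}\,C(\sigma_{0}).
\end{equation}

We put $\ep^{2}\sigma=(H,x,r+2,\ep^{2}Y)$. The orbit of $\gn$ under $Z(F)$ has dimension $d_{Z}$. It is stable under multiplication by $\ep^{2}$, which multiplies its invariant (symplectic) volume by $q^{-d_{Z}}$. Integrating first over this orbit, we get
\begin{equation}\label{scale}
C(\ep^{2}\sigma;\,\ep^{2}\gs+\gn)=q^{-d_{Z}}\,C(\sigma;\gamma).
\end{equation}

\section{Three reductions}

\subsection{Reduction to a Levi subgroup}

Let $\sigma=(H,x,r,Y)$ be a nilpotent state and let $Q=LN\in\cf^{H}$. The finite set $Q(F)\backslash H(F)/H_{x,0+}$ is a union of sets of $\fq$-points of partial flag varieties of the reductive quotient at $x$. In each double coset we choose a representative $g$ with $gx\in\cb(L)$. Let $\Xi_{Q}(\sigma)$ be the set of those $g$ for which the coset $gY$ meets $\kq$. For such $g$, the component of $gY$ along $\kl$ is nilpotent, hence it is an element $(gY)_{L}$ of $V^{L}_{gx,r}$. We put
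$$
\sigma_{Q,g}=\big(L,gx,r,(gY)_{L}\big),\qquad
\kappa(\sigma,Q,g)=q^{\delta_{H}-\delta_{L}}\,\frac{\vol(\kn_{gx,r+})}{\vol(\kn_{gx,0+})}.
$$

\begin{prop}\label{levi}
For each representative $g$, the number
$$
\frac{1}{\vol(H_{x,0+})}\int_{G_{\gamma}(F)\backslash Q(F)gH_{x,0+}}\one_{Y}(h^{-1}\gamma_{H})\,\rv^{Q}(hx)\,dh
$$
equals $\kappa(\sigma,Q,g)\,C(\sigma_{Q,g})$ if $g\in\Xi_{Q}(\sigma)$, and $0$ otherwise. Moreover, $b(\sigma_{Q,g})\leq b(\sigma)$.
\end{prop}

\begin{proof}
Replacing $(x,Y)$ by $(gx,gY)$, we can assume that $g=1$. We have $Q(F)\cap H_{x,0+}=L_{x,0+}N_{x,0+}$. Give volume $1$ to $N_{x,0+}$ and to $\kn_{x,0+}$. By (\ref{face}), the number in question is
$$
\frac{1}{\vol(L_{x,0+})}\int_{G_{\gamma}(F)\backslash L(F)}\Big[\int_{N(F)}\one_{Y}(n^{-1}l^{-1}\gamma_{H})\,dn\Big]\rv^{L}(lx)\,dl.
$$
For $X=l^{-1}\gamma_{H}$, the map $n\mapsto n^{-1}X-X$ is a bijection from $N(F)$ to $\kn(F)$, with Jacobian $|\det(\ad\,\gamma|\kn)|=q^{\delta_{L}-\delta_{H}}$. So the inner integral is $q^{\delta_{H}-\delta_{L}}\int_{\kn(F)}\one_{Y}(X+U)\,dU$. It vanishes unless $Y$ meets $\kq$ and $X$ lies in the projection of $Y\cap\kq$ to $\kl$, and then it equals $\kappa(\sigma,Q,1)$. Since $r<r_{H}$, lemma \ref{central} shows that $X\equiv l^{-1}\gamma_{L}$ modulo $\kd^{H}_{x,r+}$. So the condition on $X$ means that $l^{-1}\gamma_{L}\in Y_{L}$.

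For the last assertion, $\ad\,Y$ maps the reduction $\bar\kq$ into $[Y_{L},\bar\kl]+\bar\kn$. Hence $d(Y)\leq d(Y_{L})+2\dim N$, whereas $d_{H}=d_{L}+2\dim N$.
\end{proof}

\subsection{Reduction to a centralizer}

Let $\sigma=(H,x,r,Y)$ be a critical state. The roots $\alpha\in\Phi_{H}$ with $\val\,\alpha(\gamma)>r$ are those which vanish on a semisimple element of a Lie algebra in good characteristic, namely on the leading term of $\gamma_{H}$. So they form a Galois-stable Levi subsystem, and they define an admissible subgroup $H'\subsetneq H$. The next lemma is essentially \cite{KM}, lemma 2.3.3.

\begin{lem}\label{km}
If $y\in\cb(H)$ is tame and $\gamma_{H}\in\kd_{y,r}$, then $y\in\cb(H')$.
\end{lem}

\begin{proof}
By tame descent, we can assume that $T$ is split, that $y$ is hyperspecial, and that $r$ lies in the value group. Let $H'N$ be a parabolic subgroup of $H$, and write $y=ny_{0}$ with $n\in N(F)$, $y_{0}\in\cb(H')$. The element $n^{-1}\gamma_{H}$ lies in $\kd_{y_{0},r}$ and in $\gamma_{H}+\kn$. So $\gamma_{H}\in\kd_{y_{0},r}$ and $n^{-1}\gamma_{H}-\gamma_{H}\in\kn_{y_{0},r}$. All the eigenvalues of $\ad\,\gamma$ on $\kn$ have valuation $r$. Hence $\ad\,\gamma$ maps the lattice of depth $0$ onto the lattice of depth $r$ in each quotient of the lower central series of $\kn$. By induction along this series, $n\in N_{y_{0},0}$, and so $y=y_{0}$.
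\end{proof}

Only finitely many double cosets $H'(F)gH_{x,0+}$ satisfy $gx\in\cb(H')$, because $H'(F)$ acts cocompactly on $\cb(H')$ and $H(F)$ acts properly on $\cb(H)$. Choose a representative $g$ in each of them, and let $\bar c\in V^{H}_{gx,r}$ be the class of $\gamma_{H}-\gamma_{H'}$. Let $\Xi(\sigma)$ be the set of those $g$ for which $gY-\bar c$ is a nilpotent element of $V^{H'}_{gx,r}$, and put
$$
\sigma_{g}=(H',gx,r,gY-\bar c).
$$

\begin{prop}\label{centralizer}
We have $C(\sigma)=\sum_{g\in\Xi(\sigma)}C(\sigma_{g})$ if $\ka_{H'}=\ka_{H}$, and $C(\sigma)=0$ otherwise. Moreover, $b(\sigma_{g})=b(\sigma)$.
\end{prop}

\begin{proof}
By lemma \ref{km}, only the double cosets with $gx\in\cb(H')$ contribute. As $H'(F)\cap H_{gx,0+}=H'_{gx,0+}$, the contribution of $g$ is
$$
\frac{1}{\vol(H'_{gx,0+})}\int_{G_{\gamma}(F)\backslash H'(F)}\one_{gY}\big((\gamma_{H}-\gamma_{H'})+h^{-1}\gamma_{H'}\big)\,\rv^{H}(hgx)\,dh.
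$$
The formula follows from lemmas \ref{restrict} and \ref{vanish}. For $g\in\Xi(\sigma)$, the operator $\ad(gY)$ is invertible on $\bar\kh/\bar\kh'$. So $d(Y)-d(gY-\bar c)=\dim H-\dim H'=d_{H}-d_{H'}$.
\end{proof}

\subsection{Reduction along a Slodowy slice}

Let $\sigma=(H,x,r,Y)$ be a nilpotent state.

\begin{lem}\label{adapted}
There exist a cocharacter $\lambda$ of $H_{\mathrm{der}}$, with values in a maximal split torus whose apartment contains $x$, and an element $e\in\kd(2)$ in the coset $Y$, with the following properties. The weights of $\lambda$ on $\kd$ have absolute value at most $2\cox-2$, and for all $s$, the map
\begin{equation}\label{good}
\ad\,Y:V_{x,s}(i)\to V_{x,s+r}(i+2)
\end{equation}
is injective for $i\leq-1$ and surjective for $i\geq-1$.
\end{lem}

\begin{proof}
Take $E$ as in \S\ref{MP}, with $r\in\val(E^{\times})$. We use the cocharacters of $\mathsf H$ \emph{associated} to $Y\in\bar\kd$, for which we refer to \cite{J}, \S5, \cite{P} and \cite{M}. They depend only on the line spanned by $Y$, and they form a principal homogeneous space under the unipotent radical $R$ of the centralizer of $Y$. Each of them gives weight $2$ to $Y$, has non-negative weights on $\ker(\ad\,Y)$, and takes the values $0,1,2$ on a suitable system of simple roots. This gives the bound and the injectivity on $\bar\kd$. The surjectivity follows by duality, the Killing form being non-degenerate.

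The line spanned by $Y$ is stable under $\Theta$ and the Frobenius. As $|\Theta|$ is prime to $p$, the associated cocharacters fixed by $\Theta$ form a non-empty principal homogeneous space under the connected group $R^{\Theta}$. By Lang's theorem, one of them is fixed by the Frobenius. It is an $\fq$-rational cocharacter of the reductive quotient at $x$, so it lifts to a cocharacter $\lambda$ of a maximal split torus whose apartment contains $x$. For $e$, take the component of weight $2$ of any element of $Y$.
\end{proof}

We fix such a pair $(e,\lambda)$. If $Y=0$, it is $(0,0)$. By (\ref{good}),
\begin{equation}\label{dY}
d(Y)=\dim\kd-\dim\kd(0)-\dim\kd(1).
\end{equation}
For $t\geq r$, let
$$
x_{t}=x+\tfrac12(t-r)\lambda.
$$
By (\ref{shift}), $e$ lies in $\kd_{x_{t},t}$. Let $Y_{t}$ be its class in $V_{x_{t},t}$. The filtration at $x_{t}$ on each $\kd(i)$ is a shift of the one at $x$, so (\ref{good}) and (\ref{dY}) hold for $(x_{t},t,Y_{t})$ as well. For $t\in\bz_{(p)}$, we put $\sigma[t]=(H,x_{t},t,Y_{t})$ and
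$$
a(t)=\dim V_{x_{t},0}(\geq1)-\dim V_{x_{t},t}(\geq3).
$$
We choose a $\lambda$-stable complement $\ks_{t}$ of $[Y_{t},V_{x_{t},0}]$ in $V_{x_{t},t}$. It has weights $\leq0$. The affine space $S_{t}=Y_{t}+\ks_{t}$ is the \emph{graded Slodowy slice} at the time $t$.

We call $t$ a \emph{stop} if $V_{x_{t},t}(i)\neq0$ for some $i\neq2$, or if $V_{x_{t},0}(i)\neq0$ for some $i\neq0$. By (\ref{shift}), the stops form a discrete set. They lie in $\bz_{(p)}$, because the jumps of the filtration at $x$ do, and $|i|,|i-2|\leq2\cox<p$.

\begin{prop}\label{step}
Let $r\leq t<t'$ be elements of $\bz_{(p)}$, with $t<r_{H}$ and with no stop in the open interval $(t,t')$. Then
\begin{multline*}
C(\sigma[t])=q^{a(t)}\sum_{Y'\in S_{t'}}C(H,x_{t'},t',Y')\\
-\sum_{\substack{Q\in\cf^{H}\\Q\neq H}}\ \sum_{g\in\Xi_{Q}(\sigma[t])}\ru_{Q}\big(\bh_{Q}(gx_{t'})-\bh_{Q}(gx_{t})\big)\,\kappa(\sigma[t],Q,g)\,C(\sigma[t]_{Q,g}).
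\end{multline*}
\end{prop}

\begin{proof}
We can assume that $t=r$, and we write $x'=x_{t'}$. For $s\in(r,t')$, the lattice $\Lambda=\kd_{x_{s},s+}$ and the group $K_{1}=H_{x_{s},0+}$ don't depend on $s$. Letting $s$ tend to either end in (\ref{shift}), we find
$$
\Lambda/\kd_{x,r+}=V_{x,r}(\geq3),\qquad\Lambda/\kd_{x',t'+}=V_{x',t'}(\leq1).
$$
In the same way, $K_{1}$ fixes $x$ and $x'$, and the quotients $U^{+}=K_{1}/H_{x,0+}$ and $U^{-}=K_{1}/H_{x',0+}$ are the groups of $\fq$-points of the unipotent radicals with Lie algebras $V_{x,0}(\geq1)$ and $V_{x',0}(\leq-1)$.

The group $U^{+}$ is filtered by the weights, with quotients $V_{x,0}(i)$. An element with class $X\in V_{x,0}(i)$ changes any element of $Y+V_{x,r}(\geq3)$ by $[X,Y]$, up to terms of weight $>i+2$. By the surjectivity in (\ref{good}) and induction on $i$, the group $U^{+}$ acts transitively on $Y+V_{x,r}(\geq3)$. At the other end, we have
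$$
V_{x',t'}(\leq1)=[Y_{t'},V_{x',0}(\leq-1)]\oplus\ks_{t'}.
$$
The same induction shows that the action map $U^{-}\times S_{t'}\to Y_{t'}+V_{x',t'}(\leq1)$ is surjective. By the injectivity in (\ref{good}), the two sides have the same cardinality, so it is bijective.

For a compact open set $\Omega\subset\kd$, let $D(\Omega)=\int\one_{\Omega}(h^{-1}\gamma_{H})\,\rv^{H}(hx')\,dh$. As $K_{1}$ fixes $x'$, this measure is invariant under $K_{1}$. The two decompositions of $e+\Lambda$ give
$$
|V_{x,r}(\geq3)|\cdot D(Y)=D(e+\Lambda)=|U^{-}|\sum_{Y'\in S_{t'}}D(Y').
$$
Since $|U^{+}|\,\vol(H_{x,0+})=\vol(K_{1})=|U^{-}|\,\vol(H_{x',0+})$, we obtain
$$
\frac{D(Y)}{\vol(H_{x,0+})}=q^{a(r)}\sum_{Y'\in S_{t'}}C(H,x',t',Y').
$$
On the left hand side, we expand $\rv^{H}(hx')$ by (\ref{split}), applied to $hx$ and $hx'$. The term $Q=H$ gives $C(\sigma)$. For $Q\neq H$, the vector $\bh_{Q}(hx')-\bh_{Q}(hx)$ is constant on each double coset $Q(F)gH_{x,0+}$, because $H_{x,0+}\subset K_{1}$ fixes both points. We conclude by proposition \ref{levi}.
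\end{proof}

\begin{lem}\label{period}
We have $C(\sigma[r+2])=C(\ep^{2}\sigma)$, and the sum of $a(t)$ over $t\in[r,r+2)\cap\bz_{(p)}$ equals $d(Y)$.
\end{lem}

\begin{proof}
The element $\lambda(\ep)$ sends $x_{r+2}=x+\lambda$ to $x$, and $e$ to $\ep^{2}e$. This proves the first assertion. By (\ref{shift}) and (\ref{good}), $a(t)$ is the sum over $i\geq1$ of the dimensions of the kernels of $\ad\,Y$ on $V_{x,-i(t-r)/2}(i)$. In particular, it vanishes unless $t$ is a stop. As $t$ runs through $[r,r+2)$, the depth $-i(t-r)/2$ runs through $i$ periods of the filtration. So the sum equals
$$
\sum_{i\geq1}i\big(\dim\kd(i)-\dim\kd(i+2)\big)=\dim\kd(1)+2\sum_{i\geq2}\dim\kd(i),
$$
which is $d(Y)$ by (\ref{dY}).
\end{proof}

\begin{lem}\label{transversal}
For $Y'\in S_{t}$, we have $d(Y')\geq d(Y)$. The inequality is strict if $Y'$ is nilpotent and different from $Y_{t}$.
\end{lem}

\begin{proof}
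The curve $c\mapsto c^{2}\lambda(c)^{-1}Y'$ lies in the slice, it tends to $Y_{t}$ as $c\to0$, and $d$ is constant on it. This gives the inequality. If $Y'$ is nilpotent, the curve lies in the orbit of $Y'$. If moreover equality holds, then $Y_{t}$ lies in this orbit too. But the tangent space $[Y_{t},\bar\kd]$ meets $\ks_{t}\otimes\overline{\mathbf F}_{q}$ trivially, so $Y_{t}$ is an isolated point in the intersection of its orbit with the slice. Hence the curve is constant.
\end{proof}

\section{The path formula}\label{path}

\subsection{The arrows}

Let $\sigma=(H,x,r,Y)$ be a nilpotent state which is not terminal. We choose $(e,\lambda)$ and the slices as above. We put
$$
(R,\rho)=\begin{cases}(r_{H},\ 1),&\text{if }H\neq Z,\\ \big(r+2,\ (1-q^{-2b(\sigma)})^{-1}\big),&\text{if }H=Z.\end{cases}
$$
Let $r=t_{0}<t_{1}<\cdots<t_{k}=R$ be the subdivision of $[r,R]$ by the stops, and let $A_{j}=a(t_{0})+\cdots+a(t_{j-1})$. There are two types of arrows out of $\sigma$.

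\begin{enumerate}
\item[(I)] For $1\leq j\leq k$ and $Y'\in S_{t_{j}}\setminus\{Y_{t_{j}}\}$, an arrow $\sigma\to(H,x_{t_{j}},t_{j},Y')$ of weight $\rho\,q^{A_{j}}$.
\item[(II)] For $0\leq j<k$, $Q\in\cf^{H}\setminus\{H\}$ and $g\in\Xi_{Q}(\sigma[t_{j}])$, an arrow $\sigma\to\sigma[t_{j}]_{Q,g}$ of weight
$$
-q^{A_{j}}\,\kappa(\sigma[t_{j}],Q,g)\;\ru_{Q}\big(\bh_{Q}(gx_{t_{j+1}})-\bh_{Q}(gx_{t_{j}})\big).
$$
\end{enumerate}
The arrows out of a critical state $\sigma$ are of a third type.
\begin{enumerate}
\item[(III)] If $\ka_{H'}=\ka_{H}$, an arrow $\sigma\to\sigma_{g}$ of weight $1$ for each $g\in\Xi(\sigma)$.
\end{enumerate}
In all three cases, we discard the arrows whose target is not a state.

For a terminal state $\sigma=(Z,x,r,Y)$, we choose $e$ as in lemma \ref{adapted} and put
$$
\mu(\sigma)=\begin{cases}\vol\big(G_{\gamma}(F)\cap Z_{zx,0+}\big)^{-1},&\text{if }ze=\gn\text{ for some }z\in Z(F),\\0,&\text{otherwise.}\end{cases}
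$$
If $\gamma$ is regular semisimple, then $Z=T$ and $\mu(\sigma)=\vol(T_{0+})^{-1}$.

\begin{lem}\label{terminal}
For a terminal state, we have $C(\sigma)=\mu(\sigma)$.
\end{lem}

\begin{proof}
The argument is that of \cite{D2}, \S5.2. For each $s\in[0,1)$, choose a $\lambda$-homogeneous basis of a $\lambda$-stable complement of $[Y,V_{x,s-r}]$ in $V_{x,s}$. Let $\ks\subset\kd(\leq0)$ be the $F$-span of homogeneous lifts of these vectors. Suppose that $X\in e+\ks_{x,r+}+\kd_{x,s}$ with $s>r$. Conjugation by a suitable element of $Z_{x,s-r}$ moves $X$ into $e+\ks_{x,r+}+\kd_{x,s+}$. Passing to the limit, every element of $Y$ is conjugate under $Z_{x,0+}$ to an element of $e+\ks$.

By (\ref{good}), $\ad\,e$ is injective on $\kd(\leq-1)$ and its image contains $\kd(\geq1)$. So its rank is $d(Y)=d_{Z}$, and $\kd=[e,\kd]\oplus\ks$. The proof of lemma \ref{transversal}, over $\overline F$, shows that $e$ is the only nilpotent element of $e+\ks$ whose orbit has dimension $d_{Z}$. Hence $Y$ meets the $Z(F)$-orbit of $\gn$ only if $e$ belongs to it, and the intersection is then the orbit of $e$ under $Z_{x,0+}$. As $\rv^{Z}=1$, the lemma follows.
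\end{proof}

\subsection{Summation over the paths}

\begin{thm}\label{general}
For every state $\sigma=(H,x,r,Y)$, we have
$$
C(\sigma)=\sum_{\sigma\to\sigma_{1}\to\cdots\to\sigma_{l}}w(\sigma\to\sigma_{1})\cdots w(\sigma_{l-1}\to\sigma_{l})\,\mu(\sigma_{l}),
$$
where the sum is over the paths which end at a terminal state. The function $b$ doesn't increase along the arrows, and every path from $\sigma$ has length at most $b(\sigma)+2\,\rk(H)$.
\end{thm}

\begin{proof}
The assertion on $b$ follows from propositions \ref{levi}, \ref{centralizer} and lemma \ref{transversal}. An arrow of type I either decreases $b$ strictly or ends at a critical state, and in the latter case the next arrow has type III. The arrows of types II and III decrease the semisimple rank. This gives the bound on the length.

By lemma \ref{terminal} and induction, it is now enough to show that
\begin{equation}\label{recursion}
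C(\sigma)=\sum_{\sigma\to\tau}w(\sigma\to\tau)\,C(\tau)
\end{equation}
for every state $\sigma$ which is not terminal. For a critical state, this is proposition \ref{centralizer}. For a nilpotent state, we apply proposition \ref{step} successively to the intervals $[t_{j},t_{j+1}]$, each time to the term $Y'=Y_{t_{j}}$ of the previous step. With lemma \ref{vanish}, we get
\begin{equation}\label{segment}
C(\sigma)=q^{A_{k}}\,C(\sigma[R])+\rho^{-1}\sum_{\text{type I}}w(\sigma\to\tau)\,C(\tau)+\sum_{\text{type II}}w(\sigma\to\tau)\,C(\tau).
\end{equation}
If $H\neq Z$, then $C(\sigma[R])=0$ by lemma \ref{vanish}. If $H=Z$, there is no arrow of type II, and $C$ doesn't depend on $\gs$. By lemma \ref{period} and (\ref{scale}), the first term is then $q^{d(Y)-d_{Z}}C(\sigma)=q^{-2b(\sigma)}C(\sigma)$. In both cases we obtain (\ref{recursion}).
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
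For $M=M_{0}$, combine theorem \ref{general} with (\ref{initial}) and $b(\sigma_{0})\leq\frac12|\Phi|$. For general $M$, the equation (\ref{descent}) and proposition \ref{levi} give
\begin{equation}\label{JM}
J_{M}(\gamma)=\frac{1}{[K:K_{+}]}\sum_{L\in\cl(M_{0})}d^{G}_{M_{0}}(M,L)\sum_{g\in\Xi_{Q_{L}}(\sigma_{0})}\kappa(\sigma_{0},Q_{L},g)\,C(L,go,-\eta,0),
\end{equation}
and theorem \ref{general} applies to each term.
\end{proof}

\section{Dependence on the root valuations}\label{valuations}

\subsection{The exponential polynomials}

Let $G_{0}=G$, and for $1\leq i\leq m$, let $G_{i}$ be the admissible subgroup whose roots satisfy $\val\,\alpha(\gamma)>r_{i}$. So $G_{m}=Z$. The decomposition used in the introduction is
$$
z_{0}=\gamma-\gamma_{G},\qquad z_{i}=\gamma_{G_{i-1}}-\gamma_{G_{i}}.
$$
By (\ref{cartan}), $\val\,\alpha(z_{i})\geq r_{i}$ for every root $\alpha$. If $\alpha$ is a root of $G_{i-1}$ but not of $G_{i}$, it vanishes on $z_{j}$ for $j<i$. So $\alpha(\gamma)$ and $\alpha(z_{i})$ have the same leading term, and $\alpha(\gamma(n))$ has the leading term of $\ep^{n_{1}+\cdots+n_{i}}\alpha(\gamma)$. In particular, the groups $G_{i}$ and $G_{\gamma}$ are the same for all the $\gamma(n)$.

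We normalize the integrals by
$$
I(\sigma;\gamma)=q^{-\delta_{H}+\frac12rd_{H}}\,C(\sigma;\gamma).
$$
Multiplication of $\gs$ by $\ep^{2}$ adds $d_{H}-d_{Z}$ to $\delta_{H}$, so (\ref{scale}) becomes
\begin{equation}\label{invariant}
I(\ep^{2}\sigma;\,\ep^{2}\gs+\gn)=I(\sigma;\gamma).
\end{equation}

\begin{prop}\label{exppoly}
Let $\sigma=(H,x,r,Y)$ be a nilpotent state for $\gamma$. There are polynomials $P_{b}$ of degree at most $\dim\ka^{H}$ such that
$$
I\big(\sigma;\gamma(2n)\big)=\sum_{b(\sigma)\geq b_{1}\geq\cdots\geq b_{m}\geq0}P_{b}(n)\,q^{-2(b_{1}n_{1}+\cdots+b_{m}n_{m})},\qquad\forall\,n\in\bn^{m}.
$$
\end{prop}

\begin{proof}
We argue by induction on $\dim H$, and then on $b=b(\sigma)$. For $H=Z$ the left hand side is constant. Suppose that $r_{H}=r_{i}$, so that $H\subset G_{i-1}$. The elements $z_{j}$, $j<i$, are central in $\kh$. Hence, for any quadruple $\tau$ whose group is contained in $H$, the number $I(\tau;\gamma(2n))$ depends only on $N=n_{1}+\cdots+n_{i}$ and $n'=(n_{i+1},\dots,n_{m})$. We denote it by $f_{\tau}(N,n')$. It is enough to expand $f_{\sigma}$ in these variables, and to take $b_{1}=\cdots=b_{i}$.

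First let $N=0$. Then $r_{H}$ and $H'$ don't depend on $n'$, and by lemma \ref{central}, neither do the classes $\bar c$. So the arrows out of the states with group $H$ are the same for all $n'$. Their weights involve $n'$ only through the factor $q^{\delta_{H}-\delta_{L}}$ in type II, which disappears when (\ref{recursion}) is written in terms of $I$. In type III, the difference $\delta_{H}-\delta_{H'}$ is constant. Iterating (\ref{recursion}), we see that $f_{\sigma}(0,n')$ is a linear combination with constant coefficients of functions $f_{\tau}(0,n')$, where the $\tau$ are nilpotent states with smaller groups and with $b(\tau)\leq b$. By induction, $f_{\sigma}(0,n')$ has an expansion of the required form.

Next we pass from $N$ to $N+1$. For the element with parameters $(N+1,n')$, we have $r+2<r_{H}$. We apply proposition \ref{step} along the interval $[r,r+2]$, as in (\ref{segment}). By lemma \ref{period},
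$$
f_{\sigma}(N+1,n')=q^{-2b}f_{\ep^{2}\sigma}(N+1,n')+\sum_{\tau}c_{\tau}\,f_{\tau}(N+1,n').
$$
Here neither the finite family of quadruples $\tau$ nor the constants $c_{\tau}$ depend on $(N,n')$. By lemma \ref{vanish}, we need only keep those $\tau$ with nilpotent vector and with $b(\tau)\geq0$. Their depth is at most $r+2$, so $\ep^{-2}\tau$ is a nilpotent state for $\gamma$. By (\ref{invariant}),
\begin{equation}\label{difference}
f_{\sigma}(N+1,n')=q^{-2b}f_{\sigma}(N,n')+\varphi(N,n'),\qquad\varphi=\sum_{\tau}c_{\tau}f_{\ep^{-2}\tau}.
\end{equation}
Each $\tau$ either has group $H$ and $b(\tau)<b$, or has a group $L$ with $\dim\ka^{L}<\dim\ka^{H}$ and $b(\tau)\leq b$. By induction, $\varphi$ is a sum of terms
$$
P(N,n')\,q^{-2(b_{i}N+b_{i+1}n_{i+1}+\cdots+b_{m}n_{m})},\qquad b\geq b_{i}\geq\cdots\geq b_{m}\geq0,
$$
where $\deg P\leq\dim\ka^{H}$, with strict inequality if $b_{i}=b$. The solution of (\ref{difference}) is
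$$
f_{\sigma}(N,n')=q^{-2bN}f_{\sigma}(0,n')+\sum_{j=0}^{N-1}q^{-2b(N-1-j)}\varphi(j,n').
$$
A term of $\varphi$ with $b_{i}<b$ contributes two terms, in $q^{-2b_{i}N}$ and in $q^{-2bN}$, of degree at most $\deg P$. A term with $b_{i}=b$ contributes one term in $q^{-2bN}$, of degree at most $\deg P+1$. This finishes the induction.
\end{proof}

\begin{proof}[Proof of theorem \ref{exp}]
The element $\gs$ enters the arrows and their weights only through $r_{H}$, $\delta_{H}$, $H'$ and $\bar c$. By lemma \ref{central}, these depend only on the leading terms of the $\alpha(\gamma)$, whence (1). For (2), we multiply (\ref{JM}) by $q^{-\delta_{G}}$. The result is a linear combination with constant coefficients of the $I((L,go,-\eta,0);\gamma)$, with $\dim\ka^{L}=\dim\ka_{M}^{G}$. We conclude by proposition \ref{exppoly}.
\end{proof}

\subsection{The singular elements}

\begin{proof}[Proof of corollary \ref{singular}]
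The element $a$ exists because $p>\cox$: take the sum of the fundamental coweights for the simple roots in the unipotent radical of some $P\in\cp(M)$. Let $\gamma_{n}=\gamma+\ep^{2n}a$, and let $2n_{0}$ be larger than all the finite root valuations of $\gamma$. For $n\geq n_{0}$, the centralizer of the semisimple part of $\gamma_{n}$ is $Z\cap M$. If $Z\subset M$, the leading terms of the roots on $\gamma_{n}$ are independent of $n$. Otherwise they are those of $\gamma_{n_{0}}(0,\dots,0,2n-2n_{0})$. By theorem \ref{exp}, for every $L\in\cl(M)$,
$$
q^{-\delta(\gamma_{n})}J_{L}(\gamma_{n})=\sum_{b=0}^{|\Phi|/2}P_{L,b}(n)\,q^{-2bn},\qquad\forall\,n\geq n_{0}.
$$
By definition (\cite{A2}, and \cite{W2} for Lie algebras), Arthur's integral at $\gamma$ is the limit
$$
\lim_{n\to\infty}\sum_{L\in\cl(M)}r_{M}^{L}(\gamma,\ep^{2n}a)\,q^{-\delta(\gamma_{n})}J_{L}(\gamma_{n}),
$$
which is shown there to exist. Here $r_{M}^{M}=1$, and $r_{M}^{L}(\gamma,a')$ is a homogeneous polynomial of degree $\dim\ka_{M}^{L}$ in the valuations of the roots of $A_{M}$ on $a'$. So $r_{M}^{L}(\gamma,\ep^{2n}a)$ is a multiple of $n^{\dim\ka_{M}^{L}}$. The terms with $b>0$ tend to zero. The remaining sum $\sum_{L}r_{M}^{L}(\gamma,\ep^{2n}a)P_{L,0}(n)$ is a polynomial in $n$ with a finite limit. It is therefore constant, and its value at $n=0$ is $P_{M,0}(0)$.
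\end{proof}

\section{Counting points on the fundamental domains}

We work under the hypotheses of theorem \ref{fund}, with $K=G(\co)$ and $o\in\cb(M_{0})$. Write $M=M_{0}$, and let $X_{*}(L)\subset\ka_{L}$ be the lattice dual to $X^{*}(L)$. Let $x_{0}$ be a regular geometric point of the affine Springer fiber, and let $\Sigma_{\gamma}=\ec^{G}(x_{0})$. The fundamental domain $F_{\gamma}$ consists of the points $x$ of the affine Springer fiber with $\ec^{G}(x)\subset\Sigma_{\gamma}$. As $G_{\mathrm{der}}$ is simply connected, this condition forces $x$ to lie in the connected component of $x_{0}$ in the affine Grassmannian.

We recall two facts. The map $\bh:T(F)\to X_{*}(M)$ is surjective, with compact kernel $T(F)^{1}$ (\cite{C2}, lemma 2.6). For every $x$ in the affine Springer fiber, the orthogonal family $X_{P}=\bh_{P}(x_{0})-\bh_{P}(x)$ is positive, and the edges of $\Sigma_{\gamma}$ are linear functions of the $\val\,\alpha(\gamma)$ (Goresky, Kottwitz and MacPherson \cite{GKM}; see \cite{C2}, proposition 3.1).

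For $L\in\cl(M)$, let $N_{L}(\gamma)$ be the number of points of $X_{*}(L)$ in the projection of $\Sigma_{\gamma}$ to $\ka_{L}$. Let $c_{L}$ be the covolume of $X_{*}(M)\cap\ka^{L}$ in $\ka^{L}$, and let $J_{M}^{L}(\gamma)$ be the integral (\ref{J}) for the group $L$. The next formula is a closed form of the relation obtained recursively in \cite{C2}. Its proof follows the comparison of weight factors by Chaudouard and Laumon \cite{CL}.

\begin{prop}
We have
\begin{equation}\label{inversion}
|F_{\gamma}(\fq)|=\vol\big(T(F)^{1}\big)\sum_{L\in\cl(M)}(-1)^{\dim\ka^{L}}\,\frac{N_{L}(\gamma)}{c_{L}}\;q^{\delta_{G}-\delta_{L}}\,J_{M}^{L}(\gamma).
\end{equation}
\end{prop}

\begin{proof}
Integrating first over $T(F)$, we get
$$
|F_{\gamma}(\fq)|=\vol\big(T(F)^{1}\big)\int_{T(F)\backslash G(F)}\one_{\kg(\co)}(g^{-1}\gamma)\,\nu(go)\,dg,
$$
where $\nu(x)$ is the number of $\chi\in X_{*}(M)$ with $\chi+\ec^{G}(x)\subset\Sigma_{\gamma}$. Comparing the support functions, we see that these $\chi$ are the lattice points in the convex hull of the $X_{P}$. For each $P\in\cp(M)$, the coroots $\alpha^{\vee}$, $\alpha\in\Delta_{P}$, form a basis of $X_{*}(M)\cap\ka^{G}$. So Brion's formula \cite{B} gives
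\begin{equation}\label{brion}
\nu(x)=\lim_{\zeta\to0}\sum_{P\in\cp(M)}\frac{e^{\zeta(X_{P})}}{\prod_{\alpha\in\Delta_{P}}\big(1-e^{-\zeta(\alpha^{\vee})}\big)}.
\end{equation}
In Arthur's notation, this is $c_{G}^{-1}(\mathrm{r}\cdot\mathrm{s})_{M}$ for the $(G,M)$-families
$$
\mathrm r_{P}(\zeta)=e^{-\zeta(\bh_{P}(x))},\qquad
\mathrm s_{P}(\zeta)=e^{\zeta(\bh_{P}(x_{0}))}\prod_{\alpha\in\Delta_{P}}\frac{\zeta(\alpha^{\vee})}{1-e^{-\zeta(\alpha^{\vee})}}.
$$
By \cite{A1}, lemma 6.3 and corollary 6.4, there are numbers $\mathrm s'_{Q}$, depending only on $\mathrm s$, such that $(\mathrm r\cdot\mathrm s)_{M}=\sum_{Q\in\cf^{G}}\mathrm r_{M}^{Q}\,\mathrm s'_{Q}$ and $\sum_{Q\in\cp(L)}\mathrm s'_{Q}=\mathrm s_{L}$. For $Q\in\cp(L)$, we have $\mathrm r_{M}^{Q}=(-1)^{\dim\ka^{L}}\rv^{Q}(x)$. By proposition \ref{levi} for $\sigma_{0}$, the orbital integral with the weight $\rv^{Q}$ equals $q^{\delta_{G}-\delta_{L}}J_{M}^{L}(\gamma)$, which depends only on $L$. Finally, the restriction of $\mathrm s$ to $\ka_{L}^{*}$ is the family of the same shape for $L$, and the coroot lattice in $\ka_{L}^{G}$ has covolume $c_{G}/c_{L}$. So the analogue of (\ref{brion}) for $L$ gives $\mathrm s_{L}=c_{G}c_{L}^{-1}N_{L}(\gamma)$.
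\end{proof}

\begin{proof}[Proof of theorem \ref{fund}]
The edges of $\Sigma_{\gamma(n)}$ and the number $\delta(\gamma(n))$ are affine functions of $n$. By Brion's formula, $N_{L}(\gamma(n))$ is then a polynomial in $n$. For $\omega\in\{0,1\}^{m}$, we have $\gamma(\omega+2n)=\gamma(\omega)(2n)$. We apply proposition \ref{exppoly} to $\gamma(\omega)$ and the states $(L,o,-\eta,0)$. With (\ref{inversion}), it shows that $|F_{\gamma(n)}(\fq)|$ is an exponential polynomial on each class of $\bn^{m}$ modulo $2$. Hence its generating series is rational.
\end{proof}

\section{Hecke functions on the group}\label{hecke}

In this section, $G$ is split and $\gamma\in G(F)$ is regular semisimple, with connected centralizer $T$. The weights are defined with $Z=T$. We fix a split maximal torus $S\subset M_{0}$. Let $L\in\cl(M_{0})$, let $\kc$ be an alcove of $L$ in the apartment of $S$, and let $\mathcal I$ be its Iwahori subgroup. For $x$ in the closure of $\kc$ and $f$ in the Hecke algebra of $(L(F),\mathcal I)$, we put
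$$
C^{L}(x,f)=\frac{1}{\vol(\mathcal I)}\int_{T(F)\backslash L(F)}f(l^{-1}\gamma l)\,\rv^{L}(lx)\,dl.
$$
Let $T_{w}=\one_{\mathcal Iw\mathcal I}$, for $w$ in the extended affine Weyl group of $L$. We adapt the reduction method of He \cite{He} to the weighted setting, by means of four rules.

\subsection*{(a) Moving the point}
Let $Q=L'N\in\cf^{L}$. We have $L(F)=\bigsqcup Q(F)g\mathcal I$, where $g$ runs over representatives of $W_{L'}\backslash W_{L}$ in the normalizer of $S$. Let
$$
f_{Q,g}(l)=\vol\big(N(F)\cap g\mathcal Ig^{-1}\big)^{-1}\int_{N(F)}f(g^{-1}lng)\,dn,\qquad l\in L'(F).
$$
This function is bi-invariant under the Iwahori subgroup $L'(F)\cap g\mathcal Ig^{-1}$. For $f=T_{w}$, it counts the points in the intersections of a Schubert cell with the orbits of $N(F)$. The calculation of proposition \ref{levi} shows that the integral over $Q(F)g\mathcal I$, with the weight $\rv^{Q}$, equals $|\det(1-\Ad\gamma^{-1}|\kn)|^{-1}C^{L'}(gx,f_{Q,g})$. For $x,x'$ in the closure of $\kc$, the equation (\ref{split}) then gives
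$$
C^{L}(x',f)-C^{L}(x,f)=\sum_{Q\neq L}\sum_{g}\frac{\ru_{Q}\big(\bh_{Q}(gx')-\bh_{Q}(gx)\big)}{|\det(1-\Ad\gamma^{-1}|\kn)|}\;C^{L'}(gx,f_{Q,g}).
$$

\subsection*{(b) Cyclic shifts}
If $x$ is fixed by a simple reflection $s$, the function $l\mapsto\rv^{L}(lx)$ is right invariant under $\mathcal Is\mathcal I$. Hence $C^{L}(x,T_{s}f)=C^{L}(x,fT_{s})$, and so
$$
C^{L}(x,T_{w})=\begin{cases}C^{L}(x,T_{sws}),&\text{if }\ell(sws)=\ell(w),\\(q-1)\,C^{L}(x,T_{ws})+q\,C^{L}(x,T_{sws}),&\text{if }\ell(sws)=\ell(w)-2.\end{cases}
$$

By a theorem of He and Nie (\cite{HN}; see also \cite{He}, \S2), every $w$ can be brought to the form $w_{1}\tau$ by simple conjugations which don't increase the length. Here $w_{1}$ lies in a finite standard parabolic subgroup $W_{J}$, the element $\tau$ normalizes $J$, and $\ell(\tau^{k})=k\,\ell(\tau)$ for all $k\geq0$. In the last two rules, $w=w_{1}\tau$ has this form, and $x$ lies above the barycenter of the facet fixed by $W_{J}$ in the reduced building. This point is tame because $p>\cox$.

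\subsection*{(c) The case $\ell(\tau)>0$}
We claim that $C^{L}(x,T_{w})=0$. Let $\mathcal K=\mathcal IW_{J}\mathcal I$. We have $\mathcal K\tau\mathcal I=\mathcal I\tau\mathcal K$ and $(\mathcal I\tau\mathcal I)^{k}=\mathcal I\tau^{k}\mathcal I$. If $l^{-1}\gamma l\in\mathcal Iw\mathcal I$, then $l^{-1}\gamma^{k}l\in\mathcal K\tau^{k}\mathcal K$. So the distance from $lx$ to $\gamma^{k}lx$ equals the distance from $x$ to $\tau^{k}x$, for all $k\geq0$. Choose $k$ such that $\tau^{k}$ is a translation, necessarily non-central. In the reduced building, $lx$ then lies on an axis of $\gamma^{k}$. On the other hand, $\gamma$ acts on $\cb(T)$ as the translation by a vector $\theta\in\ka$. This vector is not in $\ka_{L}$, as $\gamma$ has no fixed point in the reduced building. All the axes of $\gamma^{k}$ are parallel, and the union of the lines parallel to $\theta$ is $\cb(Z_{L}(\theta))$. So $\rv^{L}(lx)=0$ by lemma \ref{restrict}.

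\subsection*{(d) The case $\ell(\tau)=0$}
Here $\mathcal Iw\mathcal I$ fixes the image of $x$ in the reduced building. So $C^{L}(x,T_{w})=0$ unless $\gamma$ has the Kottwitz invariant of $\tau$ and its image in $L_{\ad}(F)$ is compact. Assume this, and write the image as a commuting product $su$, with $s$ of finite order prime to $p$ and $u$ topologically unipotent. Let $H\supset T$ be the identity component of the group of fixed points of $s$ in $L$. It satisfies our assumptions on $G$, and $\cb(H)$ is the set of fixed points of $s$ on $\cb(L)$ \cite{PY}. If $l^{-1}\gamma l\in\mathcal Iw\mathcal I$, then $lx\in\cb(H)$, because $s$ is a limit of powers of $su$. As in proposition \ref{centralizer}, $C^{L}(x,T_{w})$ vanishes if $\ka_{H}\neq\ka_{L}$, and otherwise it equals
$$
\frac{1}{[\mathcal I:L_{x,0+}]}\sum_{g}\frac{1}{\vol(H_{gx,0+})}\int_{T(F)\backslash H(F)}T_{w}(g^{-1}h^{-1}\gamma hg)\,\rv^{H}(hgx)\,dh,
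$$
where $g$ runs over the classes in $H(F)\backslash L(F)/L_{x,0+}$ with $gx\in\cb(H)$. The value of $T_{w}$ is $1$ if and only if $u'=h^{-1}uh$ fixes $gx$ and the alcoves $g\kc$ and $su'g\kc$ are in relative position $w_{1}$. The second condition depends only on the image of $u'$ in the reductive quotient at $gx$. This image is unipotent, hence determined by its image for $H_{\ad}$.

Now we use the quasi-logarithm of $H_{\ad}$ attached to the Killing form (\cite{KV}, \S1.8, applied over a tame splitting field). It is an equivariant bijection $u'\mapsto X'$ from the topologically unipotent elements onto the topologically nilpotent elements of $\kd^{H}$. The element $u'$ fixes a tame point $y$ if and only if $X'\in\kd^{H}_{y,0}$, and the reductions of $u'$ and $X'$ at $y$ then determine each other. Let $X$ be the quasi-logarithm of $u$. It is regular semisimple with centralizer $T$. We obtain
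$$
C^{L}(x,T_{w})=\frac{1}{[\mathcal I:L_{x,0+}]}\sum_{g}\sum_{Y}C\big((H,gx,0,Y);X\big),
$$
where $Y$ runs over the nilpotent elements of $V^{H}_{gx,0}$ whose unipotent counterpart satisfies the condition on the alcoves. Each term is either $0$ or a path sum, by lemma \ref{vanish} and theorem \ref{general}.

\begin{proof}[Proof of theorem \ref{group}]
Conjugating $o$ and $f$ simultaneously, we can assume that the alcove lies in the apartment of $S$. By (\ref{descent}) and the calculation in (a), $J_{M}(\gamma,f)$ is a linear combination of numbers $C^{L}(x,T_{w})$. We argue by induction on $\dim L$, and then on $\ell(w)$. By (a), we can move $x$ freely in the closure of $\kc$, up to terms on smaller Levi subgroups. By (b) and the theorem of He and Nie, we can then assume that $w=w_{1}\tau$, up to terms of smaller length. The rules (c) and (d) finish the proof.
\end{proof}

\section{Calculations for the group $\gl_{2}$}

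We illustrate the formula with $G=\gl_{2}$, $K=G(\co)$ and $\gamma$ diagonal, with $\val\,\alpha(\gamma)=n$. We take $\vol(T(\co))=1$, so that $\mu=(q-1)^{2}$, and we give length $1$ to the coroot.

No arrow leaves a critical state, because $\ka_{T}\neq\ka_{G}$. So the first arrow of a path goes from $\sigma_{0}$ to a state $\sigma=(G,o,j,Y)$, where $0\leq j<n$ is an integer and $Y$ is one of the $q^{2}-1$ non-zero nilpotent vectors. It has weight $1$. The stops for $\sigma$ are the elements of $\frac12\bz$, and $a(t)$ is $1$ or $0$ according to whether $t$ is an integer or not. The slices contain no further nilpotent vector, so the second arrow has type II. There is exactly one such arrow for each of the two Borel subgroups and each of the $2(n-j)$ stops in $[j,n)$. For each of them, $\ru_{Q}=-\frac14$. At the time $j+i$ its weight is $\frac14q^{i}q^{n-j-i}$, and at the time $j+i+\frac12$ it is $\frac14q^{i+1}q^{n-j-i-1}$. Hence
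$$
J_{T}(\gamma)=\frac{(q^{2}-1)(q-1)^{2}}{|\gl_{2}(\fq)|}\sum_{j=0}^{n-1}(n-j)\,q^{n-j}=nq^{n}-\sum_{i=0}^{n-1}q^{i},
$$
in agreement with \cite{C2}, theorem 5.1. We have $q^{-n}J_{T}(\gamma)=n-\frac{1}{q-1}+\frac{q^{-n}}{q-1}$, which has the shape given by theorem \ref{exp}. By corollary \ref{singular}, the weighted orbital integral at $0$ equals $-\frac{1}{q-1}$.

\end{document}
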